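# Energy minimizers in nonlinear elasticity need not satisfy the Euler–Lagrange equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W(F)=|F|^6+54/\det F$. Clamp the unit ball of $\mathbb R^3$ along its boundary and pull two linked rings of material apart with a large smooth dead load. We prove that for every minimizer the Piola–Kirchhoff stress is not locally integrable and the Jacobian has no positive lower bound. No minimizer is Lipschitz or a limit of injective maps. This gives counterexamples to two problems of J. M. Ball. We obtain similar results without body forces for a range of Ogden-type energies. The Jacobian bound fails, in particular, for compressible Mooney–Rivlin materials. We also find the exact growth threshold for uniform approximability by homeomorphisms, and answer Krömer's questions on approximate invertibility.

## 1. Introduction

### 1.1 Setting

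We consider the polyconvex, frame-indifferent, isotropic stored energies
$$W(F)=a|F|^p+b|\operatorname{cof}F|^r+h(\det F)\quad(\det F>0),\qquad W(F)=+\infty\quad(\det F\le 0).$$
Here $h:(0,\infty)\to[0,\infty)$ is convex and $C^1$, and $h(t)\to\infty$ as $t\to0$. Throughout,
$$p\ge2,\qquad \frac p2\le r\le p,\qquad \frac1p+\frac1r\le1 .$$
The constants $a,b$ are positive, except that $b=0$ is allowed when $r=p/2$. The case $p=r=2$ is the compressible Mooney–Rivlin material.

Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain. Let $y_0$ be a smooth diffeomorphism of $\mathbb R^3$ that is the identity outside a compact set. For a smooth dead load $\ell$, put
$$E(y)=\int_\Omega \big(W(Dy)-\ell\cdot y\big)\,dx,\qquad \mathcal A=\{y\in y_0+W^{1,p}_0(\Omega;\mathbb R^3):E(y)<\infty\}.$$
Then $E$ attains its minimum on $\mathcal A$ [B77, MQY].

### 1.2 What was known

Ball [B02, Problems 5 and 6] asks to prove or disprove that, under reasonable growth conditions, minimizers satisfy

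- the weak Euler–Lagrange equation $\int_\Omega DW(Dy):D\varphi=\int_\Omega\ell\cdot\varphi$ for all $\varphi\in C_c^\infty(\Omega;\mathbb R^3)$;
- a bound $\det Dy\ge\varepsilon>0$ a.e.

Under suitable growth conditions, minimizers satisfy the energy–momentum and Cauchy-stress forms of the equilibrium equations [B02, BOP]. Both of Ball's properties hold after adding a second-gradient term [HK]. The Euler–Lagrange equation can fail for one-dimensional integrands $f(x,u,u')$ [BM]. Planar equilibria with a vanishing Jacobian exist for double-covering boundary data [BOP]. Guerra and Tione [GT] recently found a singular Lipschitz minimizer $\mathbb R^2\to\mathbb R^6$ of a smooth polyconvex functional. To my knowledge, neither of Ball's properties was known to fail in a pure displacement problem of elasticity with injective boundary data.

Lavrentiev gaps in elasticity were known to arise from cavitation [B82], from a corner with mixed boundary conditions [FHM], from self-contact of a free boundary [AKM], and from discontinuous dipoles [BHMR].

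On the topological side, Krömer [Kr], extending [B81], considered maps in $W^{1,p}$, $p>3$, with positive Jacobian. On Lipschitz domains with connected boundary he proved
$$\mathrm{AI}(\overline\Omega)\subset\mathrm{AI}(\partial\Omega)\subset\mathrm{CNC}=\mathrm{INV}.\tag{1.1}$$
Here $\mathrm{AI}(K)$ consists of the uniform limits on $K$ of continuous injective maps. CNC and INV are the Ciarlet–Nečas and Müller–Spector conditions. He asked whether the inclusions are equalities.

Almi, Krömer and Molchanova [AKM] ask for sharp conditions on $W$ under which a.e. injective deformations are limits of homeomorphisms. For $W=|F|^p+(\det F)^{-q}$, such deformations are themselves homeomorphisms if $3/p+1/q<1/2$ [VM, Kr]. Kangasniemi and Onninen [KO] gave a locally Lipschitz version of a monotone map of Bing [Bi] that is not a limit of homeomorphisms. Its distortion lies in $L^s_{\rm loc}$ for $s<1/2$. The recently announced solution of the Ball–Evans problem [OA] approximates maps that are already homeomorphisms.

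### 1.3 Results

Consider the following properties of a deformation $y\in\mathcal A$.

- **(A)** $\operatorname{ess\,inf}_K\det Dy=0$ for some compact $K\subset\Omega$.
- **(B)** $y$ is not a limit of continuous injective maps $\Omega\to\mathbb R^3$, either locally uniformly or weakly in $W^{1,p}$.
- **(C)** $Dy\notin L^\infty_{\rm loc}(\Omega)$.
- **(D)** $DW(Dy)\notin L^1_{\rm loc}(\Omega)$.

If (D) holds, the weak Euler–Lagrange equation fails: for some test function, $DW(Dy):D\varphi$ is not even integrable.

**Theorem 1.** *Let $\Omega$ be the unit ball, $y_0(x)=x$, and*
$$W(F)=|F|^6+\frac{54}{\det F}.$$
*Let $O_+,O_-\subset\Omega$ be disjoint closed round solid tori with linked core circles. Let $\chi_\pm\ge0$ be smooth, supported in $O_\pm$, and positive on the core of $O_\pm$. Take $\ell=\lambda(\chi_+-\chi_-)e_3$.*

*There is $c>0$ such that, for all large $\lambda$, every $y\in\mathcal A$ with $E(y)\le\min_{\mathcal A}E+c\lambda^{5/6}$ has properties* (A)–(D)*. In particular, every minimizer has them.*

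The constant $54$ only serves to make $W$ minimal exactly on $SO(3)$. All admissible maps in Theorem 1 are continuous and satisfy CNC and INV.

Body forces are not needed, and the phenomenon is not special to this $W$.

**Theorem 2.** *Suppose that $h(t)\le Ct^{-q}$ near $0$, where $q>0$ and*
$$\frac1p+\frac1r+\frac1q>1.\tag{1.2}$$
*Let $\ell=0$ and $M>0$. There are a domain $\Omega$, with closure diffeomorphic to a closed ball, and a diffeomorphism $y_0$ such that every $y\in\mathcal A$ with $E(y)\le\min_{\mathcal A} E+M$ has properties* (A) *and* (B).

*It also has* (C) *if $h(t)\ge c/t$ near $0$. It also has* (D) *if $|h'(t)|\ge ct^{-q-1}$ near $0$ and*
$$(q+\tfrac12)(q+1)(p-1)(r-1)\ge(p+q)(r+q).\tag{1.3}$$

For Mooney–Rivlin materials, (1.2) holds for every $q$. The energy of Theorem 1, with $(p,r,q)=(6,3,1)$, satisfies all the hypotheses.

Equality in (1.2) is equivalent to $q^2(p-1)(r-1)=(p+q)(r+q)$. Hence, whenever $1/p+1/r<1$, both (1.2) and (1.3) hold for all $q$ slightly below the threshold. So (D) occurs for arbitrarily large $p$, and also for arbitrarily large $q$.

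Since the theorems cover all almost-minimizers, they contain Lavrentiev gaps. The minimum cannot be approached by homeomorphisms or by piecewise affine maps on finite meshes. In case (C), it cannot be approached by Lipschitz maps.

Condition (1.2) is sharp for uniform approximation.

**Theorem 3.** *Let $p\ge3$. Suppose that $h(t)\ge ct^{-q}$ near $0$, where $1/p+1/r+1/q\le1$. Then, for all $\Omega$ and $y_0$, every $y\in\mathcal A$ is a uniform limit on $\overline\Omega$ of homeomorphisms.*

Thus for $W=|F|^p+(\det F)^{-q}$ with $p\ge3$, finite-energy deformations with diffeomorphic boundary data are always uniform limits of homeomorphisms **if and only if** $3/p+1/q\le1$.

**Theorem 4.** *In dimension three both inclusions in* (1.1) *can be strict, even for Lipschitz maps on domains diffeomorphic to a ball.*

These results do not decide Ball's problems in the plane, or when (1.2) fails, or when one minimizes only over limits of homeomorphisms. Theorem 3 gives uniform approximation, not approximation in $W^{1,p}$.

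### 1.4 Method

Under (1.2), two linked material circles can pass through each other at finite energy (§4). We choose data for which every low-energy deformation does this (§§5–6). A deformation that does so cannot have a Jacobian bounded below or, under (1.3), a locally integrable stress (§§2–3).

The topological model is Bing's map [Bi]. Linking of almost every pair of circles is used in [HM], and averaged linking in [FH]. The scheme of pushing a closed form forward, taking a primitive and pulling it back appears in [KO]; see the remark in §8. Boundary data taken from a singular map outside a shrinking set also appear in [BHMR].

We often use the *disc theorem* [Pa]: two orientation-preserving smooth embeddings of a closed $n$-ball into a connected oriented $n$-manifold without boundary differ by a compactly supported ambient isotopy.

## 2. Pulling back primitives

Write $J=\det Dy$. Let $\mathcal G$ be the class of $y\in W^{1,p}_{\rm loc}(\mathbb R^3;\mathbb R^3)$ such that $\operatorname{cof}Dy\in L^r_{\rm loc}$, $J>0$ a.e., and $y(x)=x$ outside a compact set. Every $y\in\mathcal A$, extended by $y_0$, lies in $\mathcal G$. The first lemma collects standard facts.

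**Lemma 2.1.** *Let $y\in\mathcal G$.*

(i) *We have $\int(\varphi\circ y)J\,dx=\int\varphi\,dz$ for every Borel $\varphi\ge0$. There is a Borel map $\iota$ with $\iota\circ y=\mathrm{id}$ and $y\circ\iota=\mathrm{id}$ a.e. Preimages of null sets under $y$ and $\iota$ are null.*

(ii) *For a locally bounded vector field $v$, the field $v^\sharp=(Dy^{-T}v)\circ\iota$ is locally integrable. Let $\varphi\in C_c^\infty(\mathbb R^3)$ and $g\in C_c^\infty(\mathbb R^3;\mathbb R^3)$, and let $v\in W^{1,s}_{\rm loc}$ for all $s<\infty$. Then*
$$\nabla(\varphi\circ\iota)=(\nabla\varphi)^\sharp,\tag{2.1}$$
$$\int v^\sharp\cdot\operatorname{curl}g\,dz=\int(g\circ y)\cdot(Dy\operatorname{curl}v)\,dx.\tag{2.2}$$

*Proof.* For smooth $g$ with $g$ and $Dg$ bounded, we have in distributions
$$\operatorname{div}\big((\operatorname{cof}Dy)^Tg\circ y\big)=J\,(\operatorname{div}g)\circ y,\qquad \operatorname{curl}\big(Dy^Tg\circ y\big)=(\operatorname{cof}Dy)^T(\operatorname{curl}g)\circ y .\tag{2.3}$$
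The first identity is the product rule: the rows of $\operatorname{cof}Dy\in L^r_{\rm loc}$ are divergence free, $g\circ y\in W^{1,p}_{\rm loc}$, and $1/p+1/r\le1$. The second follows by smooth approximation of $y$ in $W^{1,2}_{\rm loc}$.

Given $\varphi\in C_c^\infty$, take $g=\nabla\Delta^{-1}\varphi$. The field $(\operatorname{cof}Dy)^Tg\circ y-g$ has compact support and divergence $J\,\varphi\circ y-\varphi$. Hence $y$ pushes $J\,dx$ forward to Lebesgue measure. As $J>0$ a.e., preimages of null sets are null.

Up to a null set, $\mathbb R^3$ is a countable disjoint union of compact sets on which $y$ is Lipschitz. By the area formula, a.e. point has exactly one preimage in this union. This defines $\iota$ and proves (i).

By (i), the measure $v^\sharp dz$ is the push-forward of $(\operatorname{cof}Dy)v\,dx$. Testing the two identities (2.3) with $\varphi$ and $v$, respectively, gives (ii). ∎

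**Definition.** A map $y\in\mathcal G$ satisfies **(I)** on an open set $U$ if there are $\mu,\nu>0$ with $\mu\nu=1$ and
$$|Dy|^{1+\mu}J^{-\mu}\in L^1_{\rm loc}(U),\qquad |\operatorname{cof}Dy|^{1+\nu}J^{-\nu}\in L^1_{\rm loc}(U).$$

This says that $\operatorname{cof}D\iota$ and $D\iota$ lie in dual Lebesgue spaces on the images of compact subsets of $U$. It suffices to have $\mu\nu\ge1$, because $|F|^{1+\mu'}J^{-\mu'}\le|F|+|F|^{1+\mu}J^{-\mu}$ for $0<\mu'<\mu$.

**Lemma 2.2.** *Each of the following implies* (I) *on $U$:*

(a) *$1/J\in L^\infty_{\rm loc}(U)$;*

(b) *$Dy\in L^\infty_{\rm loc}(U)$ and $1/J\in L^1_{\rm loc}(U)$;*

(c) *$J^{-q}\in L^1_{\rm loc}(U)$ and $1/p+1/r+1/q\le1$;*

(d) *$S:=|\operatorname{cof}Dy|\,J^{-q-1}\in L^1_{\rm loc}(U)$ and* (1.3) *holds.*

*Proof.* For (a) take $\mu=p-1$ and $\nu=r-1$. For (b) take $\mu=\nu=1$.

Put $F=Dy$, $\theta=\frac{p-1}{p+q}$ and $\theta'=\frac{r-1}{r+q}$. Then $1+q\theta=p(1-\theta)$ and $1+q\theta'=r(1-\theta')$.

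For (c) take $\mu=q\theta$ and $\nu=q\theta'$, so that $\mu\nu\ge1$. The two functions in (I) are $(|F|^p)^{1-\theta}(J^{-q})^\theta$ and $(|\operatorname{cof}F|^r)^{1-\theta'}(J^{-q})^{\theta'}$. Hölder's inequality applies.

For (d) take $\mu=(q+\frac12)\theta$ and $\nu=(q+1)\theta'$. Then (1.3) says $\mu\nu\ge1$. The two functions are
$$(|F|^p)^{1-\theta}\big(|F|^{1/2}J^{-q-1/2}\big)^\theta\qquad\text{and}\qquad(|\operatorname{cof}F|^r)^{1-\theta'}S^{\theta'}.$$
Since $\operatorname{cof}\operatorname{cof}F=JF$, we have $J|F|\le C|\operatorname{cof}F|^2$. Hence $|F|^{1/2}J^{-q-1/2}\le CS$, and Hölder's inequality applies again. ∎

The next lemma is the main analytic step. It uses (I) only locally in the reference configuration.

**Lemma 2.3.** *Let $y\in\mathcal G$ satisfy* (I) *on $U$. Let $V\Subset U$ be a ball, let $\vartheta\in C_c^\infty(\mathbb R^3)$, and let $B\subset\mathbb R^3$ be open. Suppose that $u\in W^{1,1}_{\rm loc}(B)$ and*
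$$\nabla u=(\nabla\vartheta)^\sharp\quad\text{a.e. on }B\cap\{\iota\in V\}.$$
*Then for each compact $K\subset B$ there is $k\in W^{1,1}_{\rm loc}(V)$ such that*
$$k=\arctan(u\circ y-\vartheta)\quad\text{and}\quad\nabla k=0\qquad\text{a.e. on }V\cap\{y\in K\}.$$

*Proof.* By Hölder's inequality and Lemma 2.1(i), every field $A$ satisfies
$$\int_V|Dy|\,|A\circ y|\,dx\le\|A\|_{L^{1+\nu}}\Big(\int_V|Dy|^{1+\mu}J^{-\mu}dx\Big)^{1/(1+\mu)}.$$
Let $w\in W^{1,1+\nu}(\mathbb R^3)$ be bounded, with mollifications $w_\varepsilon$. Since preimages of null sets are null, $w_\varepsilon\circ y\to w\circ y$ boundedly a.e. Applying the inequality to $A=\nabla w_\varepsilon-\nabla w$ gives
$$w\circ y\in W^{1,1}(V),\qquad\nabla(w\circ y)=Dy^T(\nabla w)\circ y.\tag{2.4}$$

Put $\omega=\arctan(u-\vartheta\circ\iota)$. By (2.1), $\omega\in W^{1,1}_{\rm loc}(B)\cap L^\infty$ and $\nabla\omega=0$ a.e. on $\{\iota\in V\}$.

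Fix $\psi\in C_c^\infty(B)$ equal to $1$ near $K$. For $\varphi\in C_c^\infty(V)$ put $\eta=\psi\cdot(\varphi\circ\iota)$. By (2.1) and (I),
$$\int|\nabla(\varphi\circ\iota)|^{1+\nu}dz\le C\int_V|\operatorname{cof}Dy|^{1+\nu}J^{-\nu}dx<\infty,$$
so $\eta\in W^{1,1+\nu}$. Since $\eta\nabla\omega=0$ a.e., the bounded, compactly supported function $w=\eta\omega$ has gradient $\omega\nabla\eta\in L^{1+\nu}$. So (2.4) applies to it.

Set $k=(\psi\omega)\circ y$. Then $\varphi k=w\circ y\in W^{1,1}(V)$. Its gradient vanishes at a.e. point where $\nabla\varphi=0$ and $y\in K$. Since $\varphi$ can equal $1$ near any compact subset of $V$, the lemma follows. ∎

## 3. Deformations that undo a link

A *ring* $T$ is a smoothly embedded copy of $\overline{\mathbb D}\times S^1$, where $\mathbb D$ is the unit disc. Its *circles* $C(\zeta)$, $\zeta\in\mathbb D$, are the images of $\{\zeta\}\times S^1$.

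A $W^{1,p}$ map has a continuous representative on a.e. circle. The fundamental theorem of calculus and Hölder's inequality give
$$\int_{\mathbb D}\sup_{C(\zeta)}|w|^p\,d\zeta\le C\big(\|w\|_{L^p(T)}^p+\|w\|_{L^p(T)}^{p-1}\|Dw\|_{L^p(T)}\big).\tag{3.1}$$
So a weakly convergent sequence in $W^{1,p}$ has a subsequence that converges uniformly on a.e. circle.

**Definition.** Let $T_+,T_-$ be disjoint rings whose circles have linking number $\pm1$. A map $y$ **unlinks** them if there are disjoint open convex sets $B_+,B_-$ such that both sets
$$X_\pm=\{\zeta\in\mathbb D: y(C_\pm(\zeta))\subset B_\pm\}$$
have positive measure.

**Proposition 3.1.** *If $y\in\mathcal G$ unlinks $T_+$ and $T_-$, then* (I) *fails on every open set $U\supset T_+$.*

*Proof.* Define a bounded divergence-free field $j$, supported in $T_-$, by
$$\int j\cdot g\,dx=\int_{X_-}\oint_{C_-(\zeta)}g\cdot dl\;d\zeta .$$
Let $v=\operatorname{curl}(-\Delta)^{-1}j$ be its Biot–Savart field. Then $v\in W^{1,s}_{\rm loc}$ for all $s<\infty$, $\operatorname{curl}v=j$, and $v$ is smooth off $T_-$. Gauss's linking formula gives
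$$\oint_{C_+(\zeta)}v\cdot dl=\pm|X_-|\neq0\qquad\text{for all }\zeta.\tag{3.2}$$

At a.e. point where $j\ne0$ we have $y\in B_-$. So (2.2) shows that $\operatorname{curl}v^\sharp=0$ in $B_+$. As $B_+$ is convex, $v^\sharp=\nabla u$ there for some $u\in W^{1,1}_{\rm loc}(B_+)$.

Suppose that (I) holds on $U$. Choose a compact $K\subset B_+$ and a set $X\subset X_+$ of positive measure such that $y(C_+(\zeta))\subset K$ for $\zeta\in X$. Cover $T_+$ by finitely many balls $V_i\Subset U\setminus T_-$. On $V_i$, write $v=\nabla\vartheta_i$ with $\vartheta_i\in C_c^\infty(\mathbb R^3)$.

Apply Lemma 2.3 on each $V_i$, and restrict the resulting Sobolev functions to circles. For a.e. $\zeta\in X$ and every $i$, the function $u\circ y-\vartheta_i$ agrees a.e. on $C_+(\zeta)\cap V_i$ with a locally constant function. Thus $u\circ y$ defines a single-valued primitive of $v\cdot dl$ on the closed curve $C_+(\zeta)$. This contradicts (3.2). ∎

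**Corollary 3.2.** *Let $\Omega$ be homeomorphic to a ball, and let $y\in\mathcal A$ unlink two rings in $\Omega$. Then $y$ has* (A) *and* (B)*. It has* (C) *and* (D) *under the respective additional hypotheses of Theorem 2.*

*Proof.* By Proposition 3.1, (I) fails on $\Omega$. So Lemma 2.2(a) gives (A), and Lemma 2.2(b) gives (C).

For (D), note that since $r\le p$,
$$|DW(F)-h'(\det F)\operatorname{cof}F|\le C\big(|F|^{p-1}+|F||\operatorname{cof}F|^{r-1}\big)\le C\big(1+|F|^p+|\operatorname{cof}F|^r\big).$$
Hence $DW(Dy)\in L^1_{\rm loc}$ would imply $S\in L^1_{\rm loc}$, and Lemma 2.2(d) would give (I).

Suppose that (B) fails. By (3.1), some continuous injection $\phi:\Omega\to\mathbb R^3$ maps a circle $C_+$ of $T_+$ into $B_+$ and a circle $C_-$ of $T_-$ into $B_-$. Then $\phi(C_+)$ is null-homologous in $\mathbb R^3\setminus\phi(C_-)$.

By invariance of domain, $\phi$ is a homeomorphism onto an open set, which is contractible. By excision, the inclusion $\phi(\Omega)\setminus\phi(C_-)\subset\mathbb R^3\setminus\phi(C_-)$ is an isomorphism on $H_1$. So $C_+$ is null-homologous in $\Omega\setminus C_-$. This is impossible, since the circles are linked. ∎

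## 4. A finite-energy map that collapses a Hopf link to two points

Parametrize $S^3\subset\mathbb C^2$ by
$$(\cos s\,e^{i\pi\xi_1},\ \sin s\,e^{i\pi\xi_2}),\qquad 0\le s\le\tfrac\pi2,\quad\xi\in\overline Q,\quad Q=(-1,1)^2 .$$
The circles $H_+=\{s=0\}$ and $H_-=\{s=\pi/2\}$ form a Hopf link. The open box $(0,\pi/2)\times Q$ parametrizes $S^3\setminus\Sigma$ diffeomorphically, where
$$\Sigma=\{(w_1,w_2)\in S^3:w_1\in[-1,0]\text{ or }w_2\in[-1,0]\}$$
is a union of two 2-dimensional hemispheres. Let $x_\infty$ be the point $s=\pi/4$, $\xi=(\frac12,\frac12)$. We identify $S^3\setminus\{x_\infty\}$ with $\mathbb R^3$ by stereographic projection.

**Proposition 4.1.** *Assume* (1.2)*. There is a continuous $f\in\mathcal G$ such that:*

1. *$f$ is a smooth orientation-preserving embedding of $S^3\setminus\Sigma$ into $S^3$;*
2. *$f(H_+)$ and $f(H_-)$ are two distinct points;*
3. *$\det Df$ is bounded and $(\det Df)^{-q}\in L^1_{\rm loc}$.*

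*In particular, $W(Df)\in L^1_{\rm loc}$ if $h(t)\le Ct^{-q}$ near $0$.*

We write $\lesssim$ and $\approx$ for bounds up to constants that do not depend on the point.

### 4.1 The basic map

Fix $0<\alpha\le1$ and $\gamma>0$. On $Q$ put
$$m(\xi)=\frac1{1-\xi_1^2}+\frac1{1-\xi_2^2},\qquad t=\frac1m\approx\operatorname{dist}(\xi,\partial Q).$$
Then $|\nabla m|\lesssim m^2$, $\xi\cdot\nabla m\ge0$, and
$$m+\xi\cdot\nabla m=\sum_i\frac{1+\xi_i^2}{(1-\xi_i^2)^2}\approx m^2 .$$
The map $w(\xi)=m^\alpha\xi$ sends each radial segment of $Q$ increasingly onto a full ray. It satisfies
$$1+|w|^2\approx m^{2\alpha},\qquad |Dw|\lesssim m^{\alpha+1},\qquad\det Dw=m^{2\alpha-1}(m+\alpha\,\xi\cdot\nabla m)\approx m^{2\alpha+1}.$$
So $w$ is a diffeomorphism $Q\to\mathbb R^2$.

Let $\Phi:Q\to S^2\setminus\{\mathbf n\}$ be $w$ followed by inverse stereographic projection from the pole $\mathbf n$. The conformal factor of this projection is $2/(1+|w|^2)\approx t^{2\alpha}$. Hence
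$$|D\Phi|\lesssim t^{\alpha-1},\qquad|\det D\Phi|\approx t^{2\alpha-1},\qquad|\Phi-\mathbf n|\approx t^\alpha .$$
Extend $\Phi$ continuously by setting $\Phi=\mathbf n$ on $\partial Q$.

Put $\sigma=\sin s\cos s$. Let $R:[0,\pi/2]\to[0,\pi]$ be the increasing bijection whose derivative is a constant multiple of $\sigma^{\gamma-1}$. Then $\sin R\approx\sigma^\gamma$. Define
$$f_1(s,\xi)=\big(\sin R(s)\,\Phi(\xi),\ \cos R(s)\big)\in S^3\subset\mathbb R^3\times\mathbb R .$$
This is a continuous map $S^3\to S^3$. It maps $\Sigma$ onto the half great circle
$$\Lambda=\{(\sin R\;\mathbf n,\cos R):0\le R\le\pi\},$$
and sends $H_\pm$ to the endpoints of $\Lambda$. It maps $S^3\setminus\Sigma$ diffeomorphically onto $S^3\setminus\Lambda$. After composing with a reflection fixing $\Lambda$, if necessary, it preserves orientation there.

The source metric is $ds^2+\pi^2\cos^2\!s\,d\xi_1^2+\pi^2\sin^2\!s\,d\xi_2^2$, with volume element $\pi^2\sigma\,ds\,d\xi$. The target metric is $dR^2+\sin^2\!R\,g_{S^2}$. In orthonormal frames, $Df_1$ is block diagonal, with blocks
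$$R'(s)\qquad\text{and}\qquad\frac{\sin R}{\pi}\,D\Phi\,\operatorname{diag}\Big(\frac1{\cos s},\frac1{\sin s}\Big).$$
The second block has norm $\lesssim\sigma^{\gamma-1}t^{\alpha-1}$ and determinant of size $\approx\sigma^{2\gamma-1}t^{2\alpha-1}$. Therefore
$$\begin{aligned}|Df_1|&\lesssim\sigma^{\gamma-1}t^{\alpha-1},&|\operatorname{cof}Df_1|&\lesssim\sigma^{2\gamma-2}t^{\alpha-1},\\ \det Df_1&\approx\sigma^{3\gamma-2}t^{2\alpha-1},&\operatorname{dist}(f_1,\Lambda)&\approx\sigma^\gamma t^\alpha .\end{aligned}\tag{4.1}$$

### 4.2 Coiling the arc

To reach the full range (1.2), we turn $\Lambda$ into a snowflake curve, in the spirit of [DT]. Theorem 1 does not need this step: for it one can use Proposition 4.1 with $(p,r,q)=(6,6,1)$, which leads to $\beta=1$ below.

**Lemma 4.2.** *Let $\frac12<\beta\le1$ and $\varepsilon>0$, and put $\rho=\operatorname{dist}(\cdot,\Lambda)$. There is a continuous map $G:S^3\to S^3$, uniformly $\varepsilon$-close to the identity, whose restriction to $S^3\setminus\Lambda$ is a smooth orientation-preserving embedding. All singular values of $DG$ lie between $C^{-1}\rho^{\beta-1+\varepsilon}$ and $C\rho^{\beta-1-\varepsilon}$.*

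*Proof.* For $\beta=1$ take the identity. Let $\beta<1$. In a suitable stereographic chart, $\Lambda=\{0\}\times[-1,1]\subset\mathbb C\times\mathbb R$, with coordinates $(w,z)$ and $w=x_1+ix_2$. We construct a compactly supported $G$ in this chart.

Let $L$ be large and put $N=L^{1/(1-\beta)}$. Since $\beta>1/2$, we may assume $N\ge4L^2$.

*One coil.* Let $\Delta=\{|w|\le1/(4L^2)\}$. By the disc theorem there is a compactly supported isotopy $k^\tau$ of $\mathbb D$ with $k^0=\mathrm{id}$ and
$$k^1(w)=(\tfrac12+Lx_1)e^{iL^2x_2}\quad\text{on }\Delta.$$
Choose $\psi\in C_c^\infty(\mathbb D)$ with $|\psi|\le1$ and $\psi=-Lx_2$ on $\Delta$. Put
$$\Theta(w,z)=(e^{iLz}w,z),\qquad\tilde g^\tau(w,z)=(k^\tau(w),z+\tau\psi(w)),\qquad g^\tau=\Theta\circ\tilde g^\tau\circ\Theta^{-1}.$$
The velocity field $Y_\tau$ of the isotopy $g^\tau$ is smooth, periodic in $z$, and supported in $\{|w|\le1\}$. Its $z$-component is bounded by $1$.

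On $\Delta\times\mathbb R$,
$$\Theta\circ\tilde g^1(w,z)=\big((\tfrac12+Lx_1)e^{iLz},\ z-Lx_2\big).$$
Up to a rotation, the derivative of this map has columns
$$L(1,0,0),\qquad L(0,0,-1),\qquad L(0,\tfrac12+Lx_1,\tfrac1L),$$
where $\frac12+Lx_1\in[\frac14,\frac34]$. The derivatives of $\Theta^{\pm1}$ are bounded on $\Delta\times\mathbb R$ by an absolute constant. So on $\Delta\times\mathbb R$ the singular values of $Dg^1$ lie in $[L/C_0,C_0L]$, where **$C_0$ does not depend on $L$**.

*Rescaling.* For $j\ge1$ let
$$Z_j=\{|w|\le N^{-j},\ |z|\le1+3N^{-j}\}.$$
Take a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Let $g_j$ be the time-one map of the field
$$\chi\big(N^j(|z|-1)\big)\,N^{-j}Y_\tau(N^jx).$$
Then $g_j$ is supported in $Z_j$ and moves points by at most $3N^{-j}$. These fields are uniformly Lipschitz, so $Dg_j$ and $Dg_j^{-1}$ are bounded uniformly in $j$.

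Trajectories starting in $Z_{j+1}$ stay where the cutoff equals $1$. Hence $g_j(x)=N^{-j}g^1(N^jx)$ on $Z_{j+1}$. There the singular values of $Dg_j$ lie in $[L/C_0,C_0L]$.

*Iteration.* Put $G_k=g_1\circ\dots\circ g_k$ and $G_0=\mathrm{id}$. Since $g_j(Z_j)=Z_j$, the map $G_k$ is $(C_0L)^k$-Lipschitz on the convex set $Z_{k+1}$. Thus
$$|G_{k+1}-G_k|\le3N^{-1}(C_0L/N)^k .$$
For large $L$, the $G_k$ converge uniformly to a map $G$ within $6/N$ of the identity. Outside $Z_{k+1}$ we have $G=G_k$, so $G$ is a smooth embedding off $\Lambda$.

On $Z_k\setminus Z_{k+1}$ we have $\rho\approx N^{-k}$. By the chain rule, the singular values of $DG$ there lie between $C^{-1}(L/C_0)^k$ and $C(C_0L)^k$. Since $L=N^{1-\beta}$, it remains to take $L$ so large that $C_0\le N^\varepsilon$ and $G$ is $\varepsilon$-close to the identity. ∎

### 4.3 Proof of Proposition 4.1

For $\theta<1$ close to $1$, put
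$$d_1=\frac\theta p,\qquad d_2=\frac\theta r,\qquad\kappa=\frac\theta{\max(p,3)} .$$
Then $d_1\le d_2\le2d_1$. By (1.2), we can choose $\theta$ so that
$$0<1-d_1-d_2<\frac1q,\qquad0<1-3\kappa<\frac1q.\tag{4.2}$$
Indeed, $1-3\kappa\le1-d_1-d_2$ if $p\ge3$, and $1-3\kappa=1-\theta$ if $p<3$.

Set
$$\alpha=1-2d_1+d_2,\qquad\beta=\frac{1-d_1}\alpha,\qquad\gamma=\frac{1-\kappa}\beta .$$
Then $0<\alpha\le1$ and $\frac12<\beta\le1$. Let $f_2=G\circ f_1$. Given $\delta>0$, a sufficiently small $\varepsilon$ in Lemma 4.2 yields, together with (4.1),
$$|Df_2|\lesssim\sigma^{-\kappa}t^{-d_1}(\sigma t)^{-\delta},\qquad|\operatorname{cof}Df_2|\lesssim\sigma^{-2\kappa}t^{-d_2}(\sigma t)^{-\delta},$$
$$(\sigma t)^\delta\lesssim\frac{\det Df_2}{\sigma^{1-3\kappa}\,t^{1-d_1-d_2}}\lesssim(\sigma t)^{-\delta}.$$

The function $\sigma^{-A}t^{-B}$ is integrable on $S^3$ whenever $A<2$ and $B<1$. We have $p\kappa<1$, $pd_1<1$, $2r\kappa<2$, $rd_2<1$, and (4.2). Hence, for small $\delta$, the functions $|Df_2|^p$, $|\operatorname{cof}Df_2|^r$ and $(\det Df_2)^{-q}$ are integrable, and $\det Df_2$ is bounded.

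For small $\varepsilon$, the points $f_2(H_\pm)$ are distinct and $f_2(x_\infty)\notin f_2(\Sigma)$. By the disc theorem, there is a diffeomorphism $\Psi$ of $S^3$ such that $f=\Psi\circ f_2$ is the identity near $x_\infty$. Since $f^{-1}(x_\infty)=\{x_\infty\}$, this defines a continuous map of $\mathbb R^3$ that is the identity outside a compact set. On that set it obeys the same estimates.

Finally, a.e. line parallel to a coordinate axis meets $\Sigma$ in a finite set. Since $f$ is continuous and its classical derivative lies in $L^p_{\rm loc}$, it is locally absolutely continuous on a.e. such line. So $f\in W^{1,p}_{\rm loc}$. ∎

## 5. Proof of Theorem 1

Every $y\in\mathcal A$ is continuous. Its extension by the identity is a.e. injective by Lemma 2.1, so $y(\Omega)\subset\overline\Omega$. Up to an additive constant, $E$ equals
$$\tilde E(y)=\int_\Omega W(Dy)+\lambda\int_\Omega\chi_+(1-y_3)+\lambda\int_\Omega\chi_-(1+y_3),$$
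and all three integrands are nonnegative.

**Upper bound: $\min\tilde E\le C\lambda^{3/4}$.** For each pole $P=\pm e_3$ put
$$\eta_P(x)=\eta_1(|x-P|)\,\eta_2\Big(\frac{x-P}{|x-P|}\Big).$$
Here $\eta_1,\eta_2$ are smooth with values in $[0,1]$. The function $\eta_1$ is nonincreasing, equals $1$ on $[0,\frac13]$, and vanishes on $[\frac12,\infty)$. The function $\eta_2$ equals $1$ near $-P$ and is supported within angle $\pi/4$ of $-P$. Thus $\eta_P$ is supported in a truncated cone contained in $\Omega\cup\{P\}$, and $\eta_P=1$ near $\frac34P$. The two cones are disjoint.

For $0<\delta<1$, define on each cone
$$\Psi_\delta(x)=P+e(x)(x-P),\qquad e=1-(1-\delta)\eta_P,$$
and let $\Psi_\delta$ be the identity elsewhere. This map fixes $\partial\Omega$ and is smooth in $\Omega$. Since $|\nabla\eta_P|\le C/|x-P|$, it is Lipschitz uniformly in $\delta$. Since $e\ge\delta$ and $e$ is nondecreasing along rays from $P$,
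$$\det D\Psi_\delta=e^2\big(e+(x-P)\cdot\nabla e\big)\ge\delta^3 .$$

Take $f$ from Proposition 4.1. Conjugate it by a dilation so that it is the identity outside $B(0,\frac12)$. The curves $H_\pm$ are now linked round circles in $\Omega$.

Postcompose $f$ with a compactly supported diffeomorphism of $\Omega$ that sends $f(H_\pm)$ to $\pm\frac34e_3$. Precompose it with one that carries $O_\pm$ into thin neighbourhoods of $H_\pm$. This is possible because the cores of $O_\pm$ also form a Hopf link. We obtain $f_*\in\mathcal A$ with $\eta_{\pm e_3}=1$ on $f_*(O_\pm)$.

The map $y_\delta=\Psi_\delta\circ f_*$ lies in $\mathcal A$. It satisfies $\int_\Omega W(Dy_\delta)\le C\delta^{-3}$, and $|y_\delta\mp e_3|\le\delta$ on $O_\pm$. So $\tilde E(y_\delta)\le C(\delta^{-3}+\lambda\delta)$. Now take $\delta=\lambda^{-1/4}$.

**Lower bound for maps that do not unlink.** Choose rings $T_\pm\subset O_\pm$ around the cores, on which $\chi_\pm$ is bounded below by a positive constant. Suppose that $y\in\mathcal A$ does not unlink them. Take $B_\pm=\{\pm z_3>0\}$ in the definition. For one of the two signs, the function $w=1\mp y_3\ge0$ reaches a value $\ge1$ on a.e. circle of $T_\pm$.

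On such a circle, consider an arc of length $\lambda^{-1/6}$ that starts at a point where $w\ge1$. If $w\ge\frac12$ on the whole arc, then $\lambda\int w\ge\frac12\lambda^{5/6}$. Otherwise, Hölder's inequality gives $\int|w'|^6\ge2^{-6}\lambda^{5/6}$. Integrating over the circles yields
$$\tilde E(y)\ge2c\lambda^{5/6},$$
with $c>0$ independent of $y$ and $\lambda$.

**Conclusion.** For large $\lambda$ we have $C\lambda^{3/4}<c\lambda^{5/6}$. Hence every $y$ with $E(y)\le\min E+c\lambda^{5/6}$ unlinks $T_\pm$. For $(p,r,q)=(6,3,1)$, condition (1.3) reads $30\ge28$. Corollary 3.2 now gives (A)–(D). ∎

## 6. Proof of Theorem 2

**The domain and the boundary data.** Take $f$ from Proposition 4.1. Choose open balls $B_\pm$ around the points $f(H_\pm)$, with disjoint closures. Choose $s_0\in(0,\pi/8)$ so small that
$$f(\{s\le2s_0\})\subset B_+,\qquad f(\{s\ge\tfrac\pi2-2s_0\})\subset B_- .$$
The sets $T_+=\{s\le s_0\}$ and $T_-=\{s\ge\frac\pi2-s_0\}$ are linked rings. Put $K=\Sigma\cup T_+\cup T_-$.

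In our coordinates, $S^3\setminus K$ is the open box $(s_0,\frac\pi2-s_0)\times Q$. Exhaust it by smooth convex bodies $D_k\subset\operatorname{int}D_{k+1}$ with $x_\infty\in\operatorname{int}D_1$. Set $\Omega_k=S^3\setminus D_k$.

Each $\Omega_k$ is a bounded domain in $\mathbb R^3$ that contains $K$. By the disc theorem, $\overline{\Omega}_k$ is diffeomorphic to a closed ball, and $f|_{D_k}$ extends to a diffeomorphism $y_0^k$ of $S^3$. Let $\mathcal A_k$ be the admissible class for $(\Omega_k,y_0^k)$. It contains $f$.

By Corollary 3.2, it suffices to prove the following claim.

**Claim.** *For large $k$, every $y\in\mathcal A_k$ with $\int_{\Omega_k}W(Dy)\le\int_{\Omega_k}W(Df)+M$ unlinks $T_\pm$.*

Suppose that there are counterexamples $y_k$ for infinitely many $k$. Extend them by $f$, so that $y_k\in\mathcal G$. The energies $\int_{\Omega_1}W(Dy_k)$ are bounded. A subsequence therefore converges weakly in $W^{1,p}(\Omega_1)$, and a.e., to a map $y$. Clearly $y=f$ outside $K$.

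*Step 1: the range of $y$ on $K$.* Since $y_k$ is a.e. injective and preimages of null sets are null, $y_k(x)\notin f(D_k)$ for a.e. $x\in K$. The open sets $f(\operatorname{int}D_k)$ increase to $f(S^3\setminus K)$. Hence $y(x)\notin f(S^3\setminus K)$ for a.e. $x\in K$. So, for a.e. $x\in K$,
$$y(x)\in f(T_+)\cup f(T_-)\cup Z,\qquad Z:=S^3\setminus f(S^3\setminus\Sigma).$$
The set $Z\subset\mathbb R^3$ is compact. It is null by Lemma 2.1(i) applied to $f$.

*Step 2: $y$ avoids $Z$.* For an open set $O\supset Z$ and a small $\delta>0$, Lemma 2.1(i) gives
$$|K\cap\{y_k\in O\}|\le|K\cap\{\det Dy_k<\delta\}|+\frac{|O|}\delta\le\frac C{\inf_{(0,\delta)}h}+\frac{|O|}\delta .$$
By Fatou's lemma, $|K\cap\{y\in Z\}|$ satisfies the same bound. Let $|O|\to0$ and then $\delta\to0$. We conclude that $y\in f(T_+)\cup f(T_-)$ a.e. on $K$.

*Step 3: each ring goes to its own ball.* On the connected open set $\{s<2s_0\}$, the Sobolev map $y$ takes a.e. value in $B_+\cup B_-$. These balls are a positive distance apart, so $y$ takes a.e. value in only one of them. That ball is $B_+$, since $y=f$ off $K$. Therefore $y\in f(T_+)$ a.e. on $T_+$. In the same way, $y\in f(T_-)$ a.e. on $T_-$.

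Thus $y$ maps a.e. circle of $T_\pm$ into the compact set $f(T_\pm)\subset B_\pm$. By (3.1), $y_k$ unlinks $T_\pm$ for large $k$ in the subsequence. This contradiction proves the claim and the theorem. ∎

## 7. Proof of Theorem 3

A compact subset of a 3-manifold is *cellular* if it is the intersection of closed 3-cells, each contained in the interior of the previous one. We use three classical theorems.

- **Wright [Wr].** Let $y$ be a continuous surjection between closed 3-manifolds. Suppose that every fibre is connected and strongly 1-acyclic over $\mathbb Z$. The latter means that each neighbourhood $U$ of the fibre contains a neighbourhood $V$ for which $H_1(V;\mathbb Z)\to H_1(U;\mathbb Z)$ is zero. Then all but finitely many fibres are cellular.
- **Armentrout–Siebenmann [Si].** A proper surjection with cellular fibres between 3-manifolds without boundary can be approximated by homeomorphisms, within any positive continuous tolerance.
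- **Brown [Br].** A bicollared 2-sphere in $S^3$ bounds a closed 3-cell on each side.

Let $y\in\mathcal A$, extended to an element of $\mathcal G$. By Lemma 2.2(c), it satisfies (I) on $\mathbb R^3$. It is continuous, by Sobolev embedding if $p>3$ and by [VG] if $p=3$. It extends to a map $S^3\to S^3$ of degree one, which is therefore onto.

**Fibres are connected.** Let $B\subset\mathbb R^3$ be a ball and put $P=y^{-1}(B)$. If $g$ has compact support in $B$, then $g\circ y$ has compact support in $P$. So, after inserting a cutoff, (2.1) and (2.2) hold in $B$ for functions and fields that are smooth on $P$.

If $\varphi:P\to\{0,1\}$ is locally constant, (2.1) shows that $\varphi\circ\iota$ is a.e. constant on $B$. So $\varphi$ is constant, and $P$ is connected. Each fibre is a decreasing intersection of closures of such sets, and is therefore connected.

**Fibres are strongly 1-acyclic.** Let $v$ be a smooth curl-free field on $P$. By (2.2), $v^\sharp=\nabla u$ for some $u\in W^{1,1}_{\rm loc}(B)$. On a ball $V\Subset P$, write $v=\nabla\vartheta$. Lemma 2.3 with $K=y(\overline V)$ shows that $u\circ y-\vartheta$ is a.e. constant on $V$. Hence $u\circ y$ agrees a.e. with a smooth primitive of $v$ on $P$.

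By de Rham's theorem, $\operatorname{Hom}(H_1(P;\mathbb Z),\mathbb R)=0$. By Alexander duality, $H_1(P;\mathbb Z)\cong\check H^1(S^3\setminus P;\mathbb Z)$, which is torsion free. So $H_1(P;\mathbb Z)=0$. The sets $P$ include a neighbourhood basis of each fibre over $\mathbb R^3$, and the fibre over $\infty$ is a point.

**Fibres are cellular.** By Wright's theorem, the fibres are cellular except over a finite set $F$. Suppose that $F\ne\emptyset$. By the approximation theorem there is a homeomorphism $g:S^3\setminus y^{-1}(F)\to S^3\setminus F$ with
$$\operatorname{dist}(g(x),y(x))<\tfrac12\operatorname{dist}(y(x),F).$$
For $z\in F$ and small $\rho$, put $U_\rho=y^{-1}(z)\cup g^{-1}(B(z,\rho)\setminus\{z\})$. Then
$$y^{-1}\big(B(z,\tfrac23\rho)\big)\subset U_\rho\subset y^{-1}\big(B(z,2\rho)\big).$$
So $U_\rho$ is open, and it is one side of the bicollared sphere $g^{-1}(\partial B(z,\rho))$. By Brown's theorem, its closure is a 3-cell. Hence $y^{-1}(z)$ is cellular too.

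A second application of the approximation theorem gives homeomorphisms of $S^3$ that converge uniformly to $y$. After composing with small rotations, they fix $\infty$. Their restrictions converge to $y$ uniformly on $\overline\Omega$. ∎

## 8. Proof of Theorem 4

In §4 take $\alpha=\gamma=1$ and $G=\mathrm{id}$, so that $R=2s$. By (4.1), the resulting map $f=\Psi\circ f_1$ is Lipschitz, and
$$\det Df\approx\sigma t\quad\text{near }\Sigma.\tag{8.1}$$
It is injective off the null set $\Sigma$, so it satisfies CNC on every bounded domain.

**The first inclusion.** Let $\Omega$ be a large ball. Then $f$ is the identity on $\partial\Omega$, so $f\in\mathrm{AI}(\partial\Omega)$. But $f$ unlinks thin rings around $H_\pm$. The proof of (B) in Corollary 3.2 shows that $f\notin\mathrm{AI}(\overline\Omega)$.

**The second inclusion.** Consider the disjoint smooth discs
$$\Delta_1=\{\xi_2=0,\ s\ge\tfrac\pi4+\tfrac\pi8\cos\pi\xi_1\},\qquad\Delta_2=\{\xi_1=0,\ s\le\tfrac\pi4\}.$$
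Both avoid $x_\infty$. Thicken each on one side and join the two resulting balls by a thin tube. This gives a smooth ball $\Omega'\subset\mathbb R^3$ with $\Delta_1\cup\Delta_2\subset\partial\Omega'$.

Let $\Gamma\subset S^2$ be the great circle $\Phi(\{\xi_1=0\})$. The curve $f_1(\partial\Delta_2)$ bounds the disc
$$\{(\sin R\;\omega,\cos R):0\le R\le\tfrac\pi2,\ \omega\in\Gamma\}.$$
Along $f_1(\partial\Delta_1)$, the direction $\Phi(\xi_1,0)$ crosses $\Gamma$ exactly twice. At $\xi_1=0$ we have $R=3\pi/4$, which is outside the disc. At $\xi_1=\pm1$ we have $R=\pi/4$, which is inside. So $f(\partial\Delta_1)$ and $f(\partial\Delta_2)$ are disjoint and have linking number $\pm1$.

This linking number persists under uniformly small perturbations. But if $\phi$ is continuous and injective on $\partial\Omega'$, then $\phi(\partial\Delta_1)$ bounds the disc $\phi(\Delta_1)$, which misses $\phi(\partial\Delta_2)$. The linking number is then zero. Hence $f\notin\mathrm{AI}(\partial\Omega')$. ∎

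**Remark.** The Lipschitz map $f$ above is monotone: its fibres are points, figure-eights, and the two circles $H_\pm$. By (8.1), its distortion $|Df|^3/\det Df$ lies in $L^s_{\rm loc}$ for **every** $s<1$. This answers negatively the question in [KO] whether distortion in $L^{1/2}$ implies uniform approximability by homeomorphisms.

It also contradicts the case $n=3$, $k=1$ of [KO, Theorem 1.3, arXiv version], which states that distortion in $L^{1/2}_{\rm loc}$ forces preimages of balls to have trivial first real homology. The delicate step in that scheme is commuting the pull-back with the exterior derivative, which is why Lemma 2.3 assumes (I). No result of [KO] is used in this paper.
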